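# Graphs of bounded treewidth embed into every non-superreflexive Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite weighted graphs of bounded treewidth embed into every non-superreflexive Banach space, with distortion depending only on the treewidth. The case of treewidth two answers a question of Johnson and Schechtman on series-parallel graphs. For bundle graphs we replace Swift's graph-dependent bound by the constant 7.41. For diamonds of arbitrary finite branching we obtain the optimal constant 2.

## 1. Introduction

Banach spaces are real. Graphs are finite and connected, have positive edge lengths, and carry the shortest-path metric $d$. We write $c_X(M)$ for the infimum of the distortions of embeddings of $M$ into $X$.

A *bundle graph* is built from edges by series compositions and by parallel compositions of graphs of equal height. Here the height is the distance between the two terminals. This class contains Swift's finitely branching bundle graphs, and its members have treewidth at most two.

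### Previous results

Superreflexivity is characterized by the failure of uniform embeddability of binary trees (Bourgain [B]), and also of binary diamond or Laakso graphs (Johnson and Schechtman [JS]). For an arbitrary non-superreflexive $X$, the following bounds were known.

- Ostrovskii and Randrianantoanina [OR] proved $c_X(G)\le 8$ for diamond and Laakso graphs of any finite branching.
- Swift [S] proved $c_X(G)\le 2^{2p_W+1}$ for a finitely branching bundle graph with code $W$. The parameter $p_W\ge1$ does not grow under $\oslash$-powers, which gives his characterization of superreflexivity. It is unbounded over all bundle graphs. Bate and Wald [BW] apply this theorem to Laakso spaces.

Johnson and Schechtman [JS, Remark 6] asked whether all series-parallel graphs embed uniformly into every non-superreflexive space. The introduction of [OR] restates this question and asks whether uniform embeddability can fail for some family with an excluded minor. I know of no earlier answer to either question.

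More is known for the particular target $L_1$. Series-parallel graphs embed with bounded distortion [GNRS], and the optimal constant is 2 [CJLV, LR]. Spaces with a Lipschitz light map to $\mathbb R$ embed [CK]. Recent preprints of OpenAI treat bounded treewidth [O1], without an explicit constant, and planar graphs [O2]. These results do not settle the questions above, since there are nonreflexive spaces of type 2 [J2], and the finite subsets of $L_1$ do not embed uniformly into such a space.

### New results

**Theorem 1.** For every $k\ge2$ there is $C_k\le\exp(O(k^3\log k))$ such that
$$c_X(G)\le C_k$$
for every weighted graph $G$ of treewidth less than $k$ and every non-superreflexive Banach space $X$.

The case $k=3$ answers the question of Johnson and Schechtman affirmatively. By [RS], the theorem covers every family excluding a fixed planar minor. Nonplanar excluded minors are not treated here. Together with [B], it shows for each $k\ge 2$ that $X$ is non-superreflexive if and only if all graphs of treewidth less than $k$ embed uniformly into $X$.

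**Theorem 2.** Let $X$ be non-superreflexive.

**(a)** Every bundle graph $G$ satisfies $c_X(G)<7.41$.

**(b)** Diamond, Laakso and parasol graphs of any depth and any finite branching satisfy $c_X(G)\le2$. This constant is optimal.

**(c)** Let $M$ be a finite metric space and $h:M\to\mathbb R$ be 1-Lipschitz. Suppose that, for all $r>0$, every chain with steps at most $r$ and with $h$-values in an interval of length $r$ has diameter at most $Cr$. Then $c_X(M)\le16C$.

The hypothesis of (c) is the Lipschitz lightness condition of Cheeger and Kleiner. In (b), no novelty is claimed for binary diamonds; see [P, Chapter 11].

### Method and credit

Section 2 reduces both theorems to constructing random maps into $L_1(\mathbb R)$ whose lower bounds hold in a much weaker norm, which depends on the order of the line. This develops the use of equal-signs-additive bases in [OR, S].

For Theorem 1, I borrow several ideas from [O1]: a bounded list of Lipschitz functions, the update $f\pm g$ with its quadratic invariant, and the reservation of functions. The two schedules and the "youngest reservation" strategy of Section 5 also follow the plan of that paper.

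The lower bounds in [O1] come from Markov gluing of cut measures and a flow theorem, and they control only the $L_1$ norm. The new ingredient here is to keep the cuts linearly ordered, sort them when a function is reserved, and then shuffle them dyadically. A single random bit then witnesses the separation in the weaker norm. We also replace the compactness argument of [O1] by a finite one. No result of [O1] is assumed.

## 2. A transfer principle

For $\phi\in L_1(\mathbb R)$ put
$$\|\phi\|_J=\max_{t\in[-\infty,\infty]}\left|\int_{-\infty}^t\phi-\int_t^\infty\phi\right|.$$
This is a norm, and $|\int\phi|\le\|\phi\|_J\le\|\phi\|_1$.

**Proposition 3.** Let $M$ be a finite metric space and $L,c>0$. Suppose a random map $\Phi:M\to L_1(\mathbb R)$ is always $L$-Lipschitz and satisfies
$$\mathbb E\|\Phi(u)-\Phi(v)\|_J\ge c\,d(u,v)\qquad(u,v\in M).$$
Then $c_X(M)\le L/c$ for every non-superreflexive $X$.

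*Proof.* We use a theorem of Brunel and Sucheston [BS1, BS2]; see [OR, Section 2.1]. There is a space $E$, finitely representable in $X$, with a normalized basis $(e_i)$ having two properties:

- the norm of $\sum a_ie_i$ is invariant under increasing changes of the indices;
- the norm does not increase when two adjacent coefficients are replaced by their sum.

It suffices to embed $M$ into $E$.

Let $d_i=e_{2i-1}-e_{2i}$ and $\lambda(n)=\|d_1+\dots+d_n\|$. Deleting terms from $\sum a_id_i$ does not increase its norm, so $\lambda$ is nondecreasing. The identity
$$n\sum_{i\le n+1}d_i=\sum_{j\le n+1}\ \sum_{i\le n+1,\ i\ne j}d_i$$
shows that $\lambda(n)/n$ is nonincreasing.

If $\lambda$ is bounded, then $(d_i)$ is equivalent to the basis of $c_0$. In that case $E$ contains almost isometric copies of $c_0$ [J1], and $c_E(M)=1$. So assume $\lambda(n)\to\infty$.

For a finite real sequence $s=(s_0,s_1,\dots)$, put $\nu(s)=\|\sum_{i\ge1}(s_i-s_{i-1})e_i\|$. Repeating a term does not change $\nu$, and deleting an interior term does not increase it. Hence every subsequence $s'$ satisfies
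$$\nu(s')\le\nu(s)+4\|s\|_\infty.\tag{1}$$
Also, if $s$ takes the values $\pm\frac12$ and has $r$ sign changes, then
$$|\nu(s)-\lambda(\lceil r/2\rceil)|\le1.\tag{2}$$

By the law of large numbers, after an arbitrarily small decrease of $c$ we may assume that $\Phi$ is uniform on a finite list $\Phi_1,\dots,\Phi_q$. Choose $-\infty=t_0<\dots<t_b=\infty$ so that each norm $\|\Phi_j(u)-\Phi_j(v)\|_J$ is attained at some $t_i$. Define
$$p(\phi)=\frac12\left(\int_{-\infty}^{t_i}\phi-\int_{t_i}^\infty\phi\right)_{i=0}^b.$$
For $m,n\ge2$, with powers denoting repetition, define the linear map
$$\Sigma(\phi_1,\dots,\phi_q)=\Big((p(\phi_1),-p(\phi_1))^m,\dots,(p(\phi_q),-p(\phi_q))^m\Big)^n.$$
Put $K=(m+1)qn$, and suppose that $\|\phi_j\|_1\le1$ for all $j$.

Each $p(\phi_j)$ is a convex combination of sequences $\pm\frac12(-1,\dots,-1,1,\dots,1)$ with exactly one sign change. So $\Sigma$ is a convex combination of $\pm\frac12$-valued sequences with at most $(2m+1)qn\le2K$ sign changes. By (2),
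$$\nu(\Sigma)\le\lambda(K)+1.\tag{3}$$

Let $a_j=\|\phi_j\|_J$, let $\bar a$ be the mean of the $a_j$, and put $\ell=(m-1)q$. The block $(p(\phi_j),-p(\phi_j))^m$ has the subsequence $(a_j/2,-a_j/2)^{m-1}$. Thus $\Sigma$ has a subsequence consisting of $\ell n$ pairs $(x_i/2,-x_i/2)$, where $(x_i)$ has period $\ell$ and mean $\bar a$.

Take the windows of $\ell(n-1)$ consecutive pairs starting at $i=1,\dots,\ell$. Their average is $(\bar a/2,-\bar a/2)^{\ell(n-1)}$. Convexity, (1) and (2) give
$$\nu(\Sigma)\ge\bar a\,\lambda(\ell(n-1))-3\ge\bar a\,\frac{(m-1)(n-1)}{(m+1)n}\lambda(K)-3.\tag{4}$$

Map $u$ to $\sum(s_i-s_{i-1})e_i$, where $s=\Sigma(\Phi_1(u),\dots,\Phi_q(u))$. Apply (3) and (4) to $\phi_j=(\Phi_j(u)-\Phi_j(v))/(Ld(u,v))$, for which $\bar a\ge c/L$. Letting $m,n\to\infty$ finishes the proof. ∎

## 3. Shuffles

Let $I$ be a bounded half-open interval. Call a finite family $\mathcal Q$ of subintervals $[x,y)$ of $I$ *nested* if, for any two distinct members, either they are disjoint or one lies in a half of the other. Finite families of dyadic intervals are nested.

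Let $T_Q$ exchange the halves of $Q$ by translations and fix all other points. For $\varepsilon\in\{0,1\}^{\mathcal Q}$, let $T_\varepsilon$ be the composition of the maps $T_Q^{\varepsilon_Q}$, with each interval treated before those containing it. Swaps of disjoint intervals commute, so this is a well-defined measure-preserving bijection of $I$. Put
$$S_\varepsilon(x)=T_\varepsilon\big(I\cap(-\infty,x)\big).$$

**Lemma 4.** Let $Q\in\mathcal Q$.

**(a)** If $x$ is not in the interior $Q^\circ$, then $S_\varepsilon(x)$ does not depend on $\varepsilon_Q$.

**(b)** The set $Q^*=T_\varepsilon(Q)$ is a translate of $Q$. For $x\in Q$, both $Q^*$ and $S_\varepsilon(x)\setminus Q^*$ depend only on the bits of the intervals strictly containing $Q$, and not on $x$. If $Q^*_-,Q^*_+$ are the left and right halves of $Q^*$, then
$$|S_\varepsilon(x)\cap Q^*_-|-|S_\varepsilon(x)\cap Q^*_+|=(-1)^{\varepsilon_Q}\operatorname{dist}(x,\partial Q).$$

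*Proof.* Write $T_\varepsilon=T''T_Q^{\varepsilon_Q}T'$, where $T''$ collects the intervals strictly containing $Q$. The map $T''$ is a translation on $Q$. The map $T'$ preserves each half of $Q$ and the part of $I$ on each side of $Q$.

If $x\notin Q^\circ$, then $T'(I\cap(-\infty,x))$ either contains or misses $Q$. This gives (a).

If $x=\min Q+y\in Q$, that set consists of everything to the left of $Q$, together with subsets of the two halves of measures $\min(y,|Q|/2)$ and $(y-|Q|/2)_+$. These measures differ by $\min(y,|Q|-y)$. This gives (b). ∎

## 4. A random map along a tree decomposition

Let $G$ have vertex set $V$ and treewidth less than $k$. Fix a rooted tree decomposition with nonempty bags $B_t$ of size at most $k$. Thus every edge lies in a bag, and the nodes whose bags contain a given vertex form a nonempty subtree. By adding a node, we arrange that the root has one child and that the root bag is a single vertex of the child's bag.

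We use the standard separation property:

**(S)** If $t$ is on the tree path from $t'$ to $t''$, then every path in $G$ from $B_{t'}$ to $B_{t''}$ meets $B_t$. In particular, $d(x,B_t)\le d(x,B_{t'})$ for $x\in B_{t''}$.

A *job* $a$ consists of the following data.

- A connected set of non-root nodes, at which $a$ is *alive*. The job *starts* at the top node of this set. Its *base* $A_a$ is the bag of that node's parent.
- A *probe* $\mathcal H_a$. This is a finite nonempty family of 1-Lipschitz functions $V\to\mathbb R$ vanishing on $A_a$, at most four of which are nonzero at any vertex.

Probes may be random, with finitely many possible values. For $z\in V$ and nonempty $Y\subseteq V$, put
$$\operatorname{sep}_a(z,Y)=\min_{y\in Y}\max_{\phi\in\mathcal H_a}|\phi(z)-\phi(y)|.$$

**Proposition 5.** Suppose at most $m$ jobs are alive at each node. Put
$$N=m+k!,\qquad L=4N^2,\qquad\kappa=\frac1{1024k}.$$
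There is a random map $\Phi:V\to L_1(\mathbb R)$, always $L$-Lipschitz, for which the pseudometric $\rho(x,y)=\mathbb E\|\Phi(x)-\Phi(y)\|_J$ has the following properties. Let $a$ be alive at $t$, and let $z\in B_t$.

**(i)** If $y\in B_t$, then $\rho(z,y)\ge\kappa\,\mathbb E\operatorname{sep}_a(z,A_a\cup\{y\})$.

**(ii)** Suppose $a$ is alive at a node $t^*$ that is $t$ or an ancestor of $t$. Let $P$ be the bag of the parent of $t^*$. If $y$ belongs to a bag outside the subtree rooted at $t^*$, then $\rho(z,y)\ge\kappa\,\mathbb E\operatorname{sep}_a(z,A_a\cup P)$.

*Proof.* By conditioning and then averaging, we may assume that the probes are deterministic. For each job put
$$g_a=\sum_{\phi\in\mathcal H_a}\xi_{a,\phi}\,\phi,$$
where all the $\xi_{a,\phi}$ are independent and uniform on $[0,1]$. The function $g_a$ is 8-Lipschitz and vanishes on $A_a$.

Let $H$ be a power of two exceeding $\operatorname{diam}V+\sum_a\sum_{\phi\in\mathcal H_a}\|\phi\|_\infty$, and put $I=[-H,H)$. All functions constructed below take values in $(-H,H)$.

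Choose $\ell_0>0$ such that every nonzero difference $|\phi(x)-\phi(y)|$ occurring in a probe exceeds $32k\ell_0$. Let $\mathcal D$ be the family of dyadic subintervals of $I$ of length at least $\ell_0$. Take independent fair bits $\omega(a,t,Q)$, indexed by jobs, nodes and $Q\in\mathcal D$, and independent of the $\xi$'s.

**States.** The state at a node consists of functions $F_1,\dots,F_N$ on $V$ and a measure-preserving bijection
$$\Pi:\{1,\dots,N\}\times I\to[0,2HN).$$
The bijection is a translation on each of finitely many intervals. The state represents a vertex $v$ by the set
$$Z(v)=\Pi\{(i,x):x<F_i(v)\}.$$
The jobs alive at the node *own* distinct indices $i(a)$.

At the root, all $F_i$ are zero and $\Pi$ is any fixed bijection of this kind. The state at a node $t$ is obtained from a copy of the state at its parent $s$ in three steps. Each step preserves $Z(v)$ for all $v\in B_s$.

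*Step 1: release.* Jobs not alive at $t$ give up their indices. The functions and $\Pi$ do not change.

*Step 2: average and sort.* Treat the jobs $a$ starting at $t$ in a fixed order. Each has $A_a=B_s$.

At least $k!+1$ indices are unowned. So there are unowned $i\ne j$ and an enumeration $p_1,\dots,p_b$ of $B_s$ along which both $F_i$ and $F_j$ are nondecreasing. Take the first such choice in a fixed enumeration, and put $f=(F_i+F_j)/2$.

For $F\in\{F_i,F_j,f\}$ define the *slots*
$$I_l(F)=[F(p_l),F(p_{l+1})),\qquad0\le l\le b,$$
with the conventions $F(p_0)=-H$ and $F(p_{b+1})=H$. The set
$$W_l=\Pi(\{i\}\times I_l(F_i))\cup\Pi(\{j\}\times I_l(F_j))$$
has measure $2|I_l(f)|$. Split it into a left and a right part of equal measure. Redefine $\Pi$ to map $\{i\}\times I_l(f)$ and $\{j\}\times I_l(f)$ onto these two parts, by increasing measure-preserving maps. Replace $F_i,F_j$ by $f+g_a,f-g_a$.

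Since $g_a$ vanishes on $B_s$, these two indices contribute $W_0\cup\dots\cup W_{l-1}$ to $Z(p_l)$ both before and after the change.

The job $a$ now owns $i(a)=i$. Record
$$F_a=f+g_a,\qquad\pi_a=\Pi(i,\cdot),\qquad\mathcal Q_a=\{Q\in\mathcal D:Q\cap F_a(A_a)=\emptyset\}.$$
Give $a$ the bit vector $\varepsilon=0\in\{0,1\}^{\mathcal Q_a}$. Each member of $\mathcal Q_a$ lies in a slot of $f$, and $\pi_a$ is increasing on each such slot.

*Step 3: shuffle.* For each job $a$ alive at $t$, and each $Q\in\mathcal Q_a$ disjoint from $F_a(B_s)$, *refresh* the bit $\varepsilon_Q$ of $a$ by setting it equal to $\omega(a,t,Q)$. Keep its other bits. Set
$$\Pi(i(a),\cdot)=\pi_a\circ T_\varepsilon.$$
By Lemma 4(a), this preserves $Z$ on $B_s$. Note that all bits of a job are refreshed at its start.

The nodes whose bags contain $v$ form a subtree, so $Z(v)$ is the same at all of them. Let $\Phi(v)$ be the indicator function of this set.

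**Upper bound.** We claim that, at every stage, for all $u,v\in V$ and $U\subseteq\{1,\dots,N\}$,
$$\Big|\sum_{i\in U}(F_i(u)-F_i(v))\Big|\le8\,|U|\,(N-|U|)\,d(u,v).\tag{5}$$
This holds at the root. Step 2 changes the sum only if $U$ contains exactly one of $i,j$. In that case the new sum is the average of the old sums over $U\setminus\{i,j\}$ and $U\cup\{i,j\}$, plus or minus $g_a(u)-g_a(v)$. The function $q(n)=n(N-n)$ satisfies
$$\tfrac12\big(q(n-1)+q(n+1)\big)+1=q(n),$$
so (5) is preserved.

Apply (5) separately to the positive and the negative differences. For $u,v$ in a common bag this gives
$$\|\Phi(u)-\Phi(v)\|_1=\sum_i|F_i(u)-F_i(v)|\le4N^2d(u,v).$$
Summing along shortest paths gives the same bound for all pairs.

**Lower bounds.** Let $Y=A_a\cup\{y\}$ in case (i), and $Y=A_a\cup P$ in case (ii). Then $|Y|\le2k$. Assume $\tau=\operatorname{sep}_a(z,Y)>0$, and choose a power of two $\ell$ with
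$$\frac{\tau}{32k}<\ell\le\frac{\tau}{16k}.$$

In $F_a=f+g_a$, the function $f$ is independent of the coefficients of $g_a$. For each $x\in Y$, one of these coefficients enters $F_a(z)-F_a(x)$ with a multiplier of modulus at least $\tau$. Therefore
$$\mathbb P\big(|F_a(z)-F_a(x)|\le\ell\big)\le\frac{2\ell}\tau\le\frac1{8k}.$$

Since $Y\supseteq A_a\ne\emptyset$, some $\phi\in\mathcal H_a$ has $|\phi(z)|\ge\tau$. Conditionally on all the other coefficients, $F_a(z)$ is uniform on an interval of length at least $\ell$. Hence
$$\mathbb P\big(\operatorname{dist}(F_a(z),\ell\mathbb Z)<\ell/16\big)\le\tfrac14.$$

So, with probability at least $1/2$, the interval $Q\in\mathcal D$ of length $\ell$ containing $F_a(z)$ satisfies
$$Q\cap F_a(Y)=\emptyset,\qquad\operatorname{dist}(F_a(z),\partial Q)\ge\ell/16.\tag{6}$$

Fix all the $\xi$'s so that (6) holds. This determines all functions, owned indices and refresh times, because none of them depends on $\omega$. We have $Q\in\mathcal Q_a$. Let $t'$ be the last node on the path from the start of $a$ to $t$ at which the bit $\varepsilon_Q$ of $a$ is refreshed. Consider the effect of flipping the single bit $\omega(a,t',Q)$.

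The index $i(a)$ stays owned from $t'$ to $t$, so it takes no part in any later averaging on this path. The only effect on the state at $t$ is therefore to flip $\varepsilon_Q$ in the formula $\Pi(i(a),\cdot)=\pi_a\circ T_\varepsilon$.

All swaps from $\mathcal Q_a$ preserve the slots. So $Q^*$ lies in a slot, and $\pi_a$ is increasing on $Q^*$. By Lemma 4(b), the change in $\Phi(z)$ is supported on $\pi_a(Q^*)$. Its integrals to the left and to the right of the image of the midpoint of $Q^*$ are opposite, and each has modulus $\operatorname{dist}(F_a(z),\partial Q)$. The change thus has $J$-norm at least $\ell/8$.

On the other hand, $\Phi(y)$ does not change. In case (i) this follows from Lemma 4(a), as $F_a(y)\notin Q$. In case (ii), (6) shows that $\varepsilon_Q$ is refreshed at $t^*$. Then $t'$ lies in the subtree rooted at $t^*$, while $\Phi(y)$ can be computed at a node outside that subtree.

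Pair the outcomes that differ only in this bit. The triangle inequality shows that the mean of $\|\Phi(z)-\Phi(y)\|_J$ over $\omega$ is at least $\ell/16$. Hence $\rho(z,y)\ge\ell/32\ge\kappa\tau$. ∎

## 5. Proof of Theorem 1

The graph $G$ has no $K_{k+1}$ minor. We use the padded decomposition theorem for such graphs [KPR, AGGNT]. There is $\beta=\beta(k)\in(0,\frac12]$, with $1/\beta\le k^{O(1)}$, having the following property. For each $\delta>0$ there is a random partition $\mathcal P_\delta$ of $V$ into sets of diameter at most $\delta$ such that
$$\mathbb P\big(d(x,V\setminus\mathcal P_\delta(x))\ge\beta\delta\big)\ge\tfrac12\qquad(x\in V).\tag{7}$$
Here $\mathcal P_\delta(x)$ is the part containing $x$, and $d(x,\emptyset)=\infty$.

Take $m=4k^2$, let $L,\kappa$ be as in Proposition 5, and set
$$\eta=\frac{\kappa}{4L},\qquad\gamma=\frac{\beta\eta^2}{256},\qquad c=\gamma^{4k^2+2}.$$

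### The jobs

**Scale jobs.** For $\delta\in2^{\mathbb Z}$, call a node *$\delta$-active* if its bag contains two points whose distance lies in $[\delta/2,4\delta)$. The root is never active. Each component of the set of $\delta$-active nodes defines a job $a$, with probe
$$\big\{\min\{d(\cdot,A_a),\,d(\cdot,V\setminus C)\}:\ C\in\mathcal P_{\delta/2}\big\}.$$
At most $3\binom k2$ scale jobs are alive at any node.

**Anchor jobs.** We define recursively the list of anchor jobs alive at each node, ordered from oldest to youngest. The list at the root is empty. At a non-root node $t$, *retain* the following members of its list:

- the oldest job;
- for each ordered pair of distinct $p,q\in B_t$ and each $\theta\in\{1/8,\,8/\eta\}$, the oldest job $a$ satisfying
$$d(p,A_a)<\theta\,d(p,q),\tag{8}$$
if there is one.

The list at each child of a node consists of the jobs retained at that node, followed by one new job starting at the child.

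Each list has at most $2k(k-1)+2\le2k^2$ members. The job starting at the child of the root is alive at all non-root nodes. By (S), for $p\in B_t$ the numbers $d(p,A_a)$ are nonincreasing along the list at $t$.

The probe of an anchor job $a$ consists of $D_a=d(\cdot,A_a)$ and the nonzero functions among
$$\phi_{\delta,C}(x)=\min\big\{d(x,V\setminus C),\ \operatorname{dist}\big(D_a(x),\mathbb R\setminus(\delta/2,4\delta)\big)\big\},\qquad\delta\in2^{\mathbb Z},\ C\in\mathcal P_\delta.$$
All these functions are 1-Lipschitz and vanish on $A_a$. At most three of the $\phi_{\delta,C}$ are nonzero at any vertex, so this is a probe.

In total, at most $4k^2$ jobs are alive at each node. Let $\Phi$ and $\rho$ be given by Proposition 5. Note that $\rho\le Ld$.

### Pairs in one bag

**Lemma 6.** If $p,q\in B_t$, then $\rho(p,q)\ge\kappa\beta\,d(p,q)/8$.

*Proof.* Assume $p\ne q$, and choose $\delta\in2^{\mathbb Z}$ with $\delta\le d(p,q)<2\delta$. Let $a$ be the job of scale $\delta$ alive at $t$. Its base is the bag of a node that is not $\delta$-active. So $p$ and $q$ cannot both be within $\delta/4$ of $A_a$. Say $d(p,A_a)>\delta/4$.

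The probe function for $C=\mathcal P_{\delta/2}(p)$ vanishes on $A_a\cup\{q\}$. By (7), its value at $p$ is at least $\beta\delta/2$ with probability at least $1/2$. Proposition 5(i) gives $\rho(p,q)\ge\kappa\beta\delta/4$. ∎

### Distance to a separating bag

**Lemma 7.** Let $t_0,\dots,t_n$, with $n\ge1$, be a descending path of non-root nodes. Suppose that $u\in B_{t_n}$ and that $v$ belongs to a bag outside the subtree rooted at $t_1$. Then
$$\rho(u,v)\ge c\,d(u,B_{t_0}).$$

*Proof.* All jobs in this proof are anchor jobs. Put $r_i=d(u,B_{t_i})$, and put $R_a=d(u,A_a)$ for each job $a$. By (S), $r_0\ge\dots\ge r_n=0$. We may assume $r_0>0$.

Call a job *old* if it is alive at $t_0$. For an old job $a$, let $e(a)$ be the value of $r_i$ at the last node of the path at which $a$ is alive. There are at most $2k^2$ old jobs. So we can choose
$$s=\gamma^{2j}r_0,\qquad0\le j\le2k^2,$$
such that no $e(a)$ lies in $(\gamma^2s,s]$. It suffices to prove $\rho(u,v)\ge\gamma^2s$.

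The oldest job has $e=0$. From now on, let $a$ be the youngest old job with $e(a)\le\gamma^2s$. By (S), $R_a\ge r_0\ge s$.

Let $i_0\ge1$ be the first index with $r_{i_0}\le\gamma s$. The job $a$ is alive at $t_{i_0}$. Let $b$ be its immediate successor in the list there. It exists because a new job starts at $t_{i_0}$.

Every old job alive at $t_{i_0}$ has $e\le s$, and hence $e\le\gamma^2s$. So $b$ is not old. It therefore starts at one of $t_1,\dots,t_{i_0}$, and
$$R_b\ge r_{i_0-1}>\gamma s.$$

Let $t_i$ be the last node of the path at which $b$ is alive. Put $P=B_{t_i}$ and $r=r_i\le\gamma s$. Choose $p\in P$ with $d(u,p)=r$.

**Case 1: $r\le\eta R_b$.** Then $\operatorname{sep}_b(p,A_b)\ge D_b(p)\ge R_b/2$. Apply Proposition 5(ii) to $b$, with $t^*$ its starting node. This gives
$$\rho(u,v)\ge\rho(p,v)-Lr\ge\frac{\kappa R_b}2-L\eta R_b=\frac{\kappa R_b}4\ge\gamma^2s.$$

**Case 2: $r>\eta R_b$.** Now
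$$\gamma^2s<\eta\gamma s<r\le\gamma R_a.\tag{9}$$
In particular $r_i>e(a)$, so $i<n$ and $a$ is alive at $t_{i+1}$. At $t_i$, the job $b$ is still the immediate successor of $a$, and $b$ is not retained. The triangle inequality gives
$$d(p,A_b)<2r/\eta,\qquad d(p,A_a)\ge R_a/2.\tag{10}$$

We claim that every $q\in P$ satisfies
$$d(p,q)\le r/4\quad\text{or}\quad d(p,q)>4R_a.\tag{11}$$
Suppose instead that $r/4<d(p,q)\le4R_a$.

- For $\theta=8/\eta$, the job $b$ satisfies (8), by (10). Since $b$ is not retained, an older job satisfies (8), and by monotonicity so does $a$. Thus $d(p,A_a)<(8/\eta)\,d(p,q)$.
- For $\theta=1/8$, the job $a$ fails (8), by (10), and so do all older jobs. Since $b$ is not retained, it fails (8) too. Thus $d(p,q)\le8\,d(p,A_b)$.

Combining these with (9) and (10),
$$\frac{R_a}2\le d(p,A_a)<\frac{64}{\eta}\,d(p,A_b)<\frac{128\,r}{\eta^2}\le\frac{128\gamma}{\eta^2}R_a\le\frac{R_a}2.$$
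This contradiction proves (11). Call $q\in P$ *near* or *far* according to which alternative holds.

Let $t_l$, with $l>i$, be the last node of the path at which $a$ is alive. Choose $z\in B_{t_l}$ with $d(u,z)=e(a)$. By (9),
$$d(u,z)\le\gamma^2s<\gamma r/\eta\le r/4.$$
It follows that
$$R_a/2\le D_a(z)\le2R_a,\qquad d(z,p)\le R_a,\qquad d(z,P)\ge3r/4.$$

By (S), a shortest path from $z$ to $A_a$ meets $P$ at some vertex $w$. Since $d(p,w)\le d(p,z)+D_a(z)\le3R_a$, the vertex $w$ is near. For every near $q$ we then have
$$D_a(z)-D_a(q)\ge d(z,w)-d(w,q)\ge\frac{3r}4-\frac r2=\frac r4.$$
The bound $D_a(z)-D_a(q)\ge r/4$ also holds for $q\in A_a$.

Next choose $\delta\in2^{\mathbb Z}$ with $\delta\le D_a(z)<2\delta$, and let $C=\mathcal P_\delta(z)$. Every far $q$ has $d(z,q)>3R_a>\delta$, so $\phi_{\delta,C}(q)=0$. By (7), with probability at least $1/2$,
$$\phi_{\delta,C}(z)\ge\beta\delta\ge\beta r/4.$$

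Hence $\mathbb E\operatorname{sep}_a(z,A_a\cup P)\ge\beta r/8$. Proposition 5(ii), with $t=t_l$ and $t^*=t_{i+1}$, yields
$$\rho(u,v)\ge\frac{\kappa\beta r}8-\frac{L\gamma r}\eta\ge\frac{\kappa\beta r}{16}\ge\frac{\kappa\beta\eta}{16}\,\gamma s\ge\gamma^2s.\qquad∎$$

### Conclusion

Given $u,v\in V$, choose non-root nodes whose bags contain them. Their lowest common ancestor is not the root. Let $B$ be its bag. Lemma 7 gives
$$d(u,B),\ d(v,B)\le\rho(u,v)/c,$$
the bound being trivial for a vertex in $B$.

Let $p,q\in B$ be nearest to $u,v$ respectively. Then $\rho(p,q)\le(1+2L/c)\rho(u,v)$. By Lemma 6,
$$d(u,v)\le\left[\frac2c+\frac8{\kappa\beta}\Big(1+\frac{2L}c\Big)\right]\rho(u,v).$$
Proposition 3 now bounds $c_X(G)$ by $L$ times the bracket. Since $L$ and $1/\gamma$ are $\exp(O(k\log k))$, this bound is $\exp(O(k^3\log k))$. ∎

## 6. Proof of Theorem 2

Regard a graph $\Gamma$ as a length space, with its edges as intervals. Let $h:\Gamma\to I$ be continuous and piecewise linear with slopes $\pm1$. Let $\mathcal Q$ be a nested family in $I$.

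For each $Q\in\mathcal Q$, give each component of $h^{-1}(Q^\circ)$ an independent fair bit. Let $\varepsilon_Q(u)$ be the bit of the component containing $u$, or $0$ if $h(u)\notin Q^\circ$. Define
$$\Phi(u)=\mathbf 1_{S_{\varepsilon(u)}(h(u))}.$$

Cut the edges at the finitely many points where $h$ equals an endpoint of a member of $\mathcal Q$. The vector $\varepsilon(\cdot)$ is constant inside each resulting arc. By Lemma 4(a), this constant vector also computes $\Phi$ at the ends of the arc. Hence $\Phi$ is 1-Lipschitz.

Integration gives
$$\|\Phi(u)-\Phi(v)\|_J\ge|h(u)-h(v)|.\tag{12}$$
Suppose a component of $h^{-1}(Q^\circ)$ contains $u$ but not $v$. Flipping its bit leaves $\Phi(v)$ fixed, so Lemma 4(b) gives
$$\mathbb E\|\Phi(u)-\Phi(v)\|_J\ge\operatorname{dist}(h(u),\partial Q).\tag{13}$$

For a bundle graph, let $h$ be the distance from the bottom terminal. Consider a smallest piece in the construction of the graph that contains both $u$ and $v$. There are two possibilities.

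- The vertices lie on a path along which $h$ is monotone. Then (12) bounds the $J$-distance below by $d(u,v)$.
- They lie in the interiors of different branches of a parallel composition, whose terminals have heights $h_-<h_+$.

Only the second case needs attention. In that case every path from $u$ to $v$ meets one of these terminals. Put $\mu(x)=\min\{h(x)-h_-,\,h_+-h(x)\}$. Travelling through a terminal shows that
$$d(u,v)\le2\min\{\mu(u),\mu(v)\}+|h(u)-h(v)|.\tag{14}$$

**(a)** Use the random grid of intervals
$$2^U\big(\theta+2^j[n,n+1)\big),\qquad n\in\mathbb Z,\quad|j|\le j_0.$$
Here $U$ and $\theta$ are independent and uniform on $[0,1]$ and $[0,2^{j_0}]$, and $j_0$ is large enough to cover all scales used below. Let $\mathcal Q$ consist of the cells meeting $h(\Gamma)$, and take $I$ large enough to contain them.

Put $x=h(u)$ and $\mu=\mu(u)$. Inequality (13) applies to the largest cell $Q$ with $x\in Q\subset(x-\mu,x+\mu)$.

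Write a cell containing $x$ as $[x-t\ell,\,x+(1-t)\ell)$. Summed over generations, the parameters have density $dt\,d\ell/(\ell\ln2)$. Independently of them, the parent cell extends to the left or to the right with equal probability.

Up to null events, the cell fits inside $(x-\mu,x+\mu)$ when $\ell<\mu/\max(t,1-t)$. A parent extending to the left then fails to fit when $\ell>\mu/(1+t)$. The other side is symmetric. Therefore
$$\mathbb E\operatorname{dist}(x,\partial Q)=\frac\mu{\ln2}\int_0^1\min(t,1-t)\left(\frac1{\max(t,1-t)}-\frac1{1+t}\right)dt=\frac{3\ln(3/2)-1}{\ln2}\,\mu.$$
By (12)–(14) and Proposition 3,
$$c_X(G)\le1+\frac{2\ln2}{3\ln(3/2)-1}<7.41.$$

**(b)** These graphs arise by repeatedly replacing every edge by a fixed pattern. For diamonds the pattern is a set of parallel paths of length two. For parasol graphs it has one extra edge at the bottom, and for Laakso graphs one extra edge at each end.

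In each case the height intervals $[h_-,h_+)$ of the parallel compositions form a nested family. Take this family as $\mathcal Q$.

Let $Q=[h_-,h_+)$ be the interval associated with $u,v$. The bits $\varepsilon_Q(u)$ and $\varepsilon_Q(v)$ are independent. For any member strictly containing $Q$, the bits of $u$ and $v$ agree, since that member's interior contains $h_-$ or $h_+$.

By Lemma 4(b), $\Phi(u)-\Phi(v)$ is supported on a common interval $Q^*$. When $\varepsilon_Q(u)\ne\varepsilon_Q(v)$, evaluation at the midpoint of $Q^*$ shows that its $J$-norm is at least $\mu(u)+\mu(v)$. When the bits agree, use (12). By (14),
$$\mathbb E\|\Phi(u)-\Phi(v)\|_J\ge\tfrac12\big(\mu(u)+\mu(v)+|h(u)-h(v)|\big)\ge\tfrac12d(u,v).$$
Proposition 3 gives $c_X(G)\le2$. This is optimal, because Lee and Raghavendra [LR] proved that the supremum of $c_{L_1}$ over the finitely branching diamonds is 2.

**(c)** Let $\Gamma$ be the complete graph on $M$, with edge lengths $d(x,y)$. At distance $t$ from $x$ on the edge $xy$, extend $h$ by
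$$\min\{h(x)+t,\ h(y)+d(x,y)-t\}.$$
The oscillation of $h$ on an edge is then at least half its length. So two points of $M$ in one component of $h^{-1}(Q^\circ)$ are joined by a chain with steps at most $2|Q|$ and values in $Q$. Their distance is at most $2C|Q|$.

Use the random grid from (a). For $u\ne v$, let $Q$ be the cell containing $h(u)$ with
$$\frac{d(u,v)}{4C}\le|Q|<\frac{d(u,v)}{2C}.$$
Then (13) applies. Given $U$, the position of $h(u)$ in $Q$ is uniform, so its mean distance to $\partial Q$ is $|Q|/4\ge d(u,v)/(16C)$. Proposition 3 completes the proof. ∎
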